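# Superrigidity of irreducible actions of right-angled Artin groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Horbez, Huang and Ioana proved that two stably orbit equivalent irreducible actions of one-ended centerless right-angled Artin groups are conjugate. We determine exactly when all hypotheses on the second group and its action can be dropped. Every irreducible action of $G_\Gamma$ is superrigid, for stable orbit equivalence or stable $W^*$-equivalence, if and only if $\Gamma$ is connected, has no cone vertex, and has a vertex whose link is contained in the link of no other vertex. In particular, all free mixing actions of these groups are $W^*$-superrigid.

## 1. Introduction

Let $\Gamma$ be a nonempty finite simple graph and $G_\Gamma$ its right-angled Artin group (RAAG). The group determines the graph [Dr]. Write $\mathrm{lk}(v)$ for the set of neighbors of a vertex $v$, and $\mathrm{st}(v)=\mathrm{lk}(v)\cup\{v\}$. A *cone vertex* is a vertex adjacent to all the others. The group $G_\Gamma$ is one-ended with trivial center exactly when $\Gamma$ is connected and has no cone vertex.

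A free probability measure-preserving (pmp) action of a RAAG is *irreducible* if, for some identification of the group with $G_\Gamma$, every vertex acts ergodically. Free mixing actions are irreducible.

We use three equivalence relations on free ergodic pmp actions of countable groups. Each implies the next.

* Two actions are *virtually conjugate* if, after dividing by finite normal subgroups, they are induced from conjugate actions of finite-index subgroups.
* They are *stably orbit equivalent* (SOE) if their orbit relations have isomorphic restrictions to sets of positive measure.
* They are *stably $W^*$-equivalent* if their crossed products have isomorphic amplifications.

### Previous results

Let $G$ be a one-ended RAAG with trivial center. Let $G\curvearrowright X$ be irreducible and stably $W^*$-equivalent to a free ergodic pmp action $H\curvearrowright Y$. Building on Monod and Shalom [MS], Horbez, Huang and Ioana [HHI, Theorems 1–3] proved the following.

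* The actions are conjugate if $H$ is also a one-ended centerless RAAG and $H\curvearrowright Y$ is irreducible.
* They are virtually conjugate if $H\curvearrowright Y$ is mildly mixing.
* They are virtually conjugate if $G\curvearrowright X$ is a Bernoulli action.

Escalier and Horbez [EH, Part IV] obtained results of the first two kinds for graph products, again with hypotheses on both actions. To my knowledge, superrigidity for RAAGs with no hypothesis on $H\curvearrowright Y$ was known only for special families of actions, such as Bernoulli actions. For $\mathbb F_2\times\mathbb F_2$, irreducible lattices show that some hypothesis is needed; see [MS, Example 2.22].

### New results

**Theorem A.** *The following are equivalent.*

1. *The graph $\Gamma$ is connected, has no cone vertex, and has a vertex $v$ such that $\mathrm{lk}(v)\not\subseteq\mathrm{lk}(w)$ for all $w\ne v$.*
2. *Every free ergodic pmp action of a countable group that is stably $W^*$-equivalent to an irreducible action of $G_\Gamma$ is virtually conjugate to it.*
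3. *The same holds for stable orbit equivalence.*
4. *Every countable group with a free ergodic pmp action SOE to an irreducible action of $G_\Gamma$ is virtually isomorphic to $G_\Gamma$.*

*Suppose that these conditions hold and that $G_\Gamma\curvearrowright X$ is irreducible and ergodic on all finite-index subgroups (for example, free and mixing). Then the action is $W^*$-superrigid: every free ergodic pmp action with an isomorphic crossed product is conjugate to it.*

Among connected graphs without a cone vertex, (1) can fail only if there is an induced square whose opposite vertices have equal links (see Section 8). So Theorem A applies to all trees of diameter at least 3, all cycles of length at least 5, and all noncyclic RAAGs with finite outer automorphism group. It also applies to many direct products, such as $(\mathbb Z^2*\mathbb Z)\times\mathbb F_2$.

The second theorem covers all the groups considered in [HHI], including those that fail (1).

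**Theorem B.** *Let $G$ be a one-ended RAAG with trivial center and $G\curvearrowright X$ an irreducible action. Let $H$ be any RAAG and $H\curvearrowright Y$ any free ergodic pmp action. If the actions are stably $W^*$-equivalent, then $G$ embeds in $H$ with finite index and $H\curvearrowright Y$ is induced from $G\curvearrowright X$. If their crossed products are isomorphic, the actions are conjugate.*

### Method

We follow Furman [Fu1] in passing from a coupling of $G$ with an unknown group to a self-coupling of $G$. In [MS] and [HHI], mild mixing is used to make this self-coupling irreducible. We allow it to be reducible and extract locally compact groups from it, in which parabolic subgroups of $G$ sit essentially as lattices. Condition (1) forces one generator to normalize a compact open subgroup of one of these groups. This gives rigidity for that generator, and rigidity then propagates along $\Gamma$.

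## 2. Preliminaries

### Parabolic subgroups

We identify sets of vertices with induced subgraphs. Put $V^\perp=\bigcap_{v\in V}\mathrm{lk}(v)$, so that $V^{\perp\perp\perp}=V^\perp$. The subgroups $G_V=\langle V\rangle$ are *standard* and their conjugates are *parabolic*. For $P=gG_Vg^{-1}$, the *type* $\tau(P)=V$ and the subgroup $P^\perp=gG_{V^\perp}g^{-1}$ are well defined. We use three facts; for the first two see also [HHI].

* **(P1)** [CCV, Proposition 2.2], [DKR, Proposition 2.6]. The normalizer of a parabolic subgroup $P$ is $N(P)=P\times P^\perp$. Intersections of parabolic subgroups are parabolic. If $P\le Q$ are parabolic, then $P$ is parabolic in $Q$. In particular $\tau(P)\subseteq\tau(Q)$, with equality only if $P=Q$.
* **(P2)** [Mi, Lemma 6.4]. If $P$ is parabolic and $g^n\in P$ for some $n\neq0$, then $g\in P$. In particular RAAGs are torsion-free.
* **(P3)** [Ba]. Two elements of a RAAG either commute or freely generate a free group.

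**Lemma 2.1.** *A commensurated subgroup $D_0$ of a RAAG $D$ is trivial in each of the following cases.*

(a) *The graph of $D$ is not a join, and $D_0$ lies in a proper parabolic subgroup.*

(b) *The center of $D$ is trivial and $D_0$ is amenable.*

*Proof.* (a) By (P2), commensurable subgroups lie in the same parabolic subgroups. So the smallest parabolic subgroup $P\ge D_0$ is normal, and $D=P\times P^\perp$. Since $P\ne D$, we get $P=1$.

(b) By (P3), $D_0$ is abelian. If $a\in D_0$ and $g\in D$, then $a$ commutes with $ga^ng^{-1}$ for some $n\ge1$. By (P3), $a$ commutes with $g$. Hence $a=1$. ∎

**Lemma 2.2.** *Suppose $\Gamma$ is connected and has no cone vertex. There are a vertex $s$ and nontrivial standard subgroups $A,B,C,D$ with*
$$s\in A\le D,\qquad A=C^\perp,\quad C=A^\perp,\qquad B=D^\perp,\quad D=B^\perp,$$
*such that $C$ and $D$ have trivial center and $\tau(D)$ is not a join. If $\Gamma$ satisfies (1) of Theorem A, we can also arrange one of the following:*

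(I) *$s$ is central in $N(A)$;*

(II) *$\tau(D)$ is disconnected, and its component containing $s$ is a clique with at least two vertices.*

Note that $B\le C$, that $A$ and $B$ commute, and that $A\cap B=1$.

*Proof.* Choose $s$ whose star is maximal for inclusion. Let $I$ be the clique of vertices with that star, so $I^\perp=\mathrm{st}(s)\setminus I$. This set is nonempty, because $\Gamma$ is connected and not a clique. It has no cone vertex, by maximality of $\mathrm{st}(s)$. Put $C=G_{I^\perp}$ and $A=C^\perp$. Since $\tau(A)\cap\mathrm{st}(s)=I$, the clique $I$ is a component of $\tau(A)$.

If $\tau(A)\ne I$, take $D=A$ and $B=C$.

If $\tau(A)=I$, then (I) holds. Pick $w$ at distance 2 from $s$. The set $I\cup\{w\}$ is not a join, and $(I\cup\{w\})^\perp\neq\emptyset$. Let $V\supseteq I\cup\{w\}$ be maximal with these two properties. By maximality, $V$ is a factor of the finest join decomposition of $V^{\perp\perp}$. Any other factor would lie in $V^\perp\cap V^{\perp\perp}=\emptyset$. So $V=V^{\perp\perp}$, and we take $D=G_V$ and $B=D^\perp$.

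Finally, let $v$ be as in (1), and choose $s$ above with $\mathrm{st}(s)\supseteq\mathrm{st}(v)$. Then $s$ has the same property as $v$. Indeed, if $s\ne v$ and $\mathrm{lk}(s)\subseteq\mathrm{lk}(w)$, then $w\in\mathrm{lk}(v)\subseteq\mathrm{st}(s)$ and $w\notin\mathrm{lk}(s)$, so $w=s$. Thus $I=\{s\}$ forces $\tau(A)=I$. So (II) holds whenever $\tau(A)\ne I$. ∎

### Trees

For a vertex $u$, the group $G=G_\Gamma$ is an HNN extension of $G_{\Gamma\setminus u}$ over $G_{\mathrm{lk}(u)}$. Let $T_u$ be its oriented Bass–Serre tree, with base vertex $o$ and edge set $G/G_{\mathrm{lk}(u)}$. Let $\overline T_u$ be the set of vertices and ends, with the topology generated by half-trees. It is compact and metrizable, and half-trees are clopen.

**Lemma 2.3.** (a) *If $C$ is parabolic with trivial center and $u\in\tau(C)$, then $C$ fixes no probability measure on $\overline T_u$.*

(b) *Let $R$ be parabolic and let $g\mapsto\bar g$ be the projection $N(R)\to R$. There are Borel maps $\lambda_n:\prod_{w\in\tau(R)}\mathrm{Prob}(\overline T_w)\to\mathrm{Prob}(R)$ such that, for every $g\in N(R)$,*
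$$\sup_\eta\|\lambda_n(g\eta)-\bar g\lambda_n(\eta)\|_1\to0.$$

*Proof.* We may assume that $C$ and $R$ are standard.

(a) The element $u$ translates an axis through $o$, so a $u$-invariant probability measure is carried by the two ends of this axis. Choose $u'\in\tau(C)\setminus\mathrm{st}(u)$. It fixes $o$, preserves orientations, and fixes neither edge of the axis at $o$. Hence it moves the pair of ends to a disjoint pair.

(b) For $w\in\tau(R)$, the orbit $S_w=Ro$ is the vertex set of a subtree of $T_w$, fixed pointwise by $R^\perp$. Given $p\in S_w$ and $\zeta\in\overline T_w$, walk from $p$ towards $\zeta$ for as long as this is possible inside $S_w$, and then stay still. Let $\lambda^w_n(p,\zeta)$ be the average of the Dirac masses at the first $n$ positions.

The walks from two adjacent vertices differ by a shift. So
$$\|\lambda_n^w(o,g\zeta)-\bar g\lambda_n^w(o,\zeta)\|_1\le 2\,d(o,go)/n .$$
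Integrate $\lambda^w_n(o,\cdot)$ against $\eta_w$ and take the product over $w$. By (P1), $R$ acts freely on $\prod_wS_w$, since the type of a stabilizer omits every $w\in\tau(R)$. So there is an $R$-equivariant map $\prod_wS_w\to R$. Push the product measure forward by it. ∎

### Couplings

A *coupling* of countable groups $G$ and $H$ is a nonzero standard $\sigma$-finite measure space $(\Sigma,m)$ with commuting free measure-preserving actions of $G$ and $H$, each having a fundamental domain of finite measure. Quotients carry the measure of a fundamental domain.

Free ergodic pmp actions $G\curvearrowright X$ and $H\curvearrowright Y$ are SOE exactly when there is a coupling with $X\cong\Sigma/H$ and $Y\cong\Sigma/G$, up to normalization of the measures [Fu2, Section 3]. An orbit equivalence gives a coupling with $m(\Sigma/G)=m(\Sigma/H)$.

We ignore null sets. Partitions are countable, with pieces of positive measure. A partition is *invariant* under a group if the group permutes its pieces. We often use the following elementary fact.

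* **(F)** If a countable group acts freely, preserving $m$ and with a fundamental domain, and if $F,F'$ have finite measure, then $m(gF\cap F')\to0$ as $g\to\infty$.

Let $P\le G$ and $Q\le H$, and let $X$ be a fundamental domain for $Q$ in a $(P\times Q)$-invariant set. The condition $g\cdot x:=(g,c(g,x))x\in X$ defines a measure-preserving action of $P$ on $X$ and a cocycle $c:P\times X\to Q$.

Finally, let $G$ be a one-ended centerless RAAG. For every free ergodic pmp action, $L^\infty(X)\rtimes G$ has a unique Cartan subalgebra up to unitary conjugacy. This follows from [PV, Theorem 1.2 and Remark 1.3] and [OP, Theorem 2.3(5)], as explained in [HHI]. Hence for such actions:

* **(W)** Stable $W^*$-equivalence implies SOE, and isomorphism of crossed products implies orbit equivalence.

## 3. Recognizing subgroups

In this section $\Omega$ is a coupling of two RAAGs $G$ and $H$. No ergodicity is assumed. We use a coupling version of the parabolic supports of Horbez and Huang [HH].

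Let $P\le G$ and $Q\le H$ be parabolic. For a $(P\times Q)$-invariant set $E$, let $n_E(\omega)$ be the number of $Q$-orbits in $E\cap H\omega$. This function is $(P\times H)$-invariant, and $m(E/Q)=\int_{\Omega/H}n_E$. Call $E$ a *witness for $P\prec Q$* if $n_E$ is bounded. If $m(E/Q)<\infty$, then $E$ is the union of the witnesses $E\cap\{n_E\le n\}$.

Write $P\prec_\omega Q$ if $\omega$ lies in the essential union of all witnesses. Exchanging the roles of $G$ and $H$ defines $P\succ_\omega Q$. Write $P\sim_\omega Q$ if both relations hold. There are only countably many parabolic subgroups, so null sets cause no difficulty.

The intersection of witnesses for $P\prec Q$ and $P\prec Q'$ is a witness for $P\prec Q\cap Q'$. By (P1), there is therefore a smallest parabolic subgroup $\sigma_\omega(P)$ with $P\prec_\omega\sigma_\omega(P)$. Likewise there is a smallest $\check\sigma_\omega(Q)$ with $\check\sigma_\omega(Q)\succ_\omega Q$. By construction,
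$$\sigma_{(g,h)\omega}(gPg^{-1})=h\,\sigma_\omega(P)\,h^{-1}.\tag{3.1}$$
In particular, the set $\{\omega:\sigma_\omega(P)=R\}$ is a witness for $N(P)\prec N(R)$.

**Lemma 3.1.** *Almost everywhere, $P\prec_\omega Q$ and $P'\succ_\omega Q$ imply $P\le P'$. Also, $P\sim_\omega Q$ implies $Q=\sigma_\omega(P)$.*

*Proof.* Let $E$ and $E'$ be witnesses for $P\prec Q$ and $P'\succ Q$ whose intersection is not null. The function $gP'\mapsto m((E\cap gE')/Q)$ on $G/P'$ is $P$-invariant and positive at $P'$. It is summable, because $\sum_{gP'}1_{gE'}$ is bounded. So the $P$-orbit of $P'$ is finite, and (P2) gives $P\le P'$. The second assertion follows from the first with $G$ and $H$ exchanged. ∎

The next lemma is a boundary argument in the tradition of Adams [Ad] and of proper proximality [BIP].

**Lemma 3.2.** *Let $P_1,P_2\le G$ be commuting parabolic subgroups and let $u$ be a vertex of the graph of $H$. Put*
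$$W=\{\omega:\tau(\sigma_\omega(P_2))\not\subseteq\mathrm{lk}(u)\}.$$
*There is a measurable map $W\to\mathrm{Prob}(\overline T_u)$ that is $P_1$-invariant and $H$-equivariant.*

*Proof.* The set $W$ is $(P_1P_2\times H)$-invariant. Let $X$ be a fundamental domain for $H$ in $W$, with cocycle $c$. Let $\mathsf E=H/H_{\mathrm{lk}(u)}$ be the edge set of $T_u$.

The skew product $X\times\mathsf E$ is isomorphic to $W/H_{\mathrm{lk}(u)}$. It has no nonzero $P_2$-invariant $L^2$-function, since the level sets of such a function would give $P_2\prec_\omega H_{\mathrm{lk}(u)}$ on part of $W$.

For finite $\mathsf F\subseteq\mathsf E$, the vector of least norm in the closed convex hull of the $P_2$-orbit of $1_{X\times\mathsf F}$ is invariant, hence zero. Thus $\inf_{k\in P_2}\langle k1_{X\times\mathsf F},1_{X\times\mathsf F}\rangle=0$. Exhausting $\mathsf E$, we get $k_n\in P_2$ such that
$$m\{x\in X:c(k_n,x)\mathsf F\cap\mathsf F\ne\emptyset\}\to0\quad\text{for every finite }\mathsf F.\tag{3.2}$$

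Put $p_n(x)=c(k_n,x)^{-1}o$ and fix $g\in P_1$. Since $gk_n=k_ng$,
$$q_n(x):=c(g,x)^{-1}p_n(g\cdot x)=c(k_n,x)^{-1}c(g,k_n\cdot x)^{-1}o .$$
So an edge $e$ separates $p_n(x)$ from $q_n(x)$ only if $c(k_n,x)e$ lies on the segment $[o,c(g,k_n\cdot x)^{-1}o]$. The distribution of this segment does not depend on $n$. By (3.2), the measure of the set of such $x$ tends to zero.

Indicators of half-trees generate a dense subalgebra of $C(\overline T_u)$. Hence $\delta_{p_n}-\delta_{q_n}\to0$ weak-$*$ in $L^1(X,C(\overline T_u))^*$. Any weak-$*$ cluster point $\xi:X\to\mathrm{Prob}(\overline T_u)$ of $(\delta_{p_n})$ therefore satisfies $\xi(g\cdot x)=c(g,x)\xi(x)$ for all $g\in P_1$. Extend it $H$-equivariantly to $W$. ∎

Call a parabolic subgroup *admissible* if it equals $C^\perp$ for some parabolic subgroup $C$ with trivial center. The groups $A$ and $B$ of Lemma 2.2 are admissible. Related recognition results appear in [HH], [HHI] and [EH].

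**Proposition 3.3.** *If $P\le G$ is admissible, then $P\sim_\omega\sigma_\omega(P)$ for almost every $\omega$.*

*Proof.* Write $P=C^\perp$ with $C$ centerless. If $\sigma_\omega(P)=R$, then $P\le\check\sigma_\omega(R)$ by Lemma 3.1, and we must prove equality. By (P1), it suffices to show that for each parabolic $R\le H$ and each $u\in\tau(C)$ the set
$$E=\{\omega:\sigma_\omega(P)=R,\ \ \tau(\check\sigma_\omega(R))\not\subseteq\mathrm{lk}(u)\}$$
is null. Suppose it is not. It is $(C\times N(R))$-invariant and $m(E/N(R))<\infty$. We apply Lemma 3.2 in both directions.

* Applied to the pair $R^\perp,R$, it gives an $R^\perp$-invariant, $C$-equivariant map $\xi:E\to\mathrm{Prob}(\overline T_u)$.
* Applied to the pair $C,P$ and to each $w\in\tau(R)$, it gives a $C$-invariant, $N(R)$-equivariant map $\eta:E\to\prod_{w\in\tau(R)}\mathrm{Prob}(\overline T_w)$. Here we use that $w\notin\mathrm{lk}(w)$.

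Let $X$ be a fundamental domain for $N(R)$ in $E$, with normalized measure and cocycle $c:C\times X\to N(R)$. With $\lambda_n$ as in Lemma 2.3(b), put
$$\mu_n=\int_X\sum_{r\in R}\lambda_n(\eta(x))(r)\;\xi(r^{-1}x)\,dx\ \in\mathrm{Prob}(\overline T_u).$$
For $g\in C$ and $c=c(g,x)$, we have $g\,\xi(r^{-1}x)=\xi((\bar cr)^{-1}(g\cdot x))$ and $\eta(g\cdot x)=c\,\eta(x)$. Therefore
$$\|g\mu_n-\mu_n\|\le\int_X\big\|\overline{c(g,x)}\,\lambda_n(\eta(x))-\lambda_n(c(g,x)\eta(x))\big\|_1\,dx\to0$$
by dominated convergence. A cluster point of $(\mu_n)$ is $C$-invariant, contradicting Lemma 2.3(a). ∎

## 4. Proof of Theorem B

By (W), there is a coupling $\Sigma$ with $X=\Sigma/H$ and $Y=\Sigma/G$. Identify $G$ with $G_\Gamma$ so that all vertices act ergodically on $X$. Take $s,A,B$ from Lemma 2.2.

By Proposition 3.3, each set $\{x:\sigma_x(A)=R\}$ is covered by sets that witness both $A\prec R$ and $A\succ R$. Since $A$ is ergodic on $X$, every non-null $(A\times R)$-invariant set $E$ has $m(E/R)\ge m(\Sigma/H)$. So these witnesses split into finitely many $(A\times R)$-ergodic components.

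As $R$ varies, the components form an $(N(A)\times H)$-invariant partition of $\Sigma$. By ergodicity of $A$, the group $H$ is transitive on its pieces. The stabilizer in $H$ of a piece contains the corresponding $R$ with finite index, so it equals $R$ by (P2).

Do the same for $B$. Choose pieces $F_A$ and $F_B$, with stabilizers $R$ and $R'$, such that $F=F_A\cap F_B$ is not null. Since $A\cap B=1$, the set $F$ meets the $G$-orbits in sets of bounded size. So $m(F)<\infty$, and (F) gives $R\cap R'=1$.

On $F$ we have $A\le N(B)\prec_x N(R')$, so $R\le R'\times R'^\perp$. A parabolic subgroup of this product splits as a product. Hence $R\le R'^\perp$.

Choose $\beta\in H$ with $(s,\beta)F_B=F_B$. By (3.1), $\beta$ normalizes $R'$, so we may take $\beta\in R'^\perp$. Poincaré recurrence on $X$ gives $n\ge1$ and $h\in H$ such that $(s^n,h)F\cap F$ is not null. Then $(s^n,h)$ preserves both $F_A$ and $F_B$. Thus $h\in R$ and $h\beta^{-n}\in R'\cap R'^\perp=1$. By (P2), $\beta\in R$, and so $(s,\beta)F=F$.

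Now $HF$ is $s$-invariant, hence conull. As $R\cap R'=1$, the set $F$ is a fundamental domain for $H$. Its cocycle satisfies $c(s,\cdot)=\beta$.

We propagate as in [HHI, Lemma 4.2]. Suppose $c(v,\cdot)=\gamma$ is constant and $u$ is adjacent to $v$. Then $c(u,v\cdot x)=\gamma c(u,x)\gamma^{-1}$. By recurrence, $c(u,x)$ commutes with a positive power of $\gamma$, hence with $\gamma$ by (P3). So $c(u,\cdot)$ is $v$-invariant, and therefore constant. Since $\Gamma$ is connected, $c$ is a homomorphism $\alpha:G\to H$.

The kernel of $\alpha$ preserves $F$, so it is trivial by (F). The space $Y$ is the disjoint union of the images of the sets $hF$, for $h\in H/\alpha(G)$. Thus $Y$ is induced from $X$, and
$$[H:\alpha(G)]=m(\Sigma/G)/m(\Sigma/H).$$
This index is finite, and it equals $1$ for an orbit equivalence. ∎

If both actions satisfy the hypotheses made on $G\curvearrowright X$, then this ratio and its inverse are both integers. This recovers [HHI, Theorem 1].

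## 5. From a coupling to a locally compact group

Now let $\Sigma$ be a coupling of a RAAG $G$ with an arbitrary countable group $H$. Let $P\le G$ be an admissible subgroup that acts ergodically on $\Sigma/H$.

**Proposition 5.1.** *There is a partition $\mathcal P_P$ of $\Sigma$, permuted transitively by $H$, such that each piece $F$ and its stabilizer $H_F\le H$ satisfy the following.*

(a) *$gF=F$ for $g\in N(P)$, and $gF\cap F$ is null for $g\in G\setminus N(P)$.*

(b) *On $S=F/P$, the group $H_F$ is ergodic and $P^\perp$ has a fundamental domain of finite measure.*

(c) *$S\times S$ is a countable union of $H_F$-invariant sets, each of which has horizontal and vertical slices of bounded measure.*

*Proof.* The space $\Omega=(\Sigma\times\Sigma)/H$ is a coupling of $G$ with itself. We view its subsets as $H$-invariant subsets of $\Sigma^2$ and write $\prec_{x,y}$, $\sigma_{x,y}$, and so on. If $E$ is a witness for $Q_1\prec Q_2$, then its slices $E_x=\{y:(x,y)\in E\}$ satisfy
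$$m(E_x/Q_2)\le\|n_E\|_\infty\,m(\Sigma/G).\tag{5.1}$$

We claim that for almost every $(x,y,z)$, the relations $Q_1\prec_{x,y}Q_2$ and $Q_2\prec_{y,z}Q_3$ imply $Q_1\prec_{x,z}Q_3$. Given witnesses $E$ and $E'$ for the first two relations, put
$$f(x,z)=m\big(\{y:(x,y)\in E,\ (y,z)\in E'\}/Q_2\big).$$
This is a $(Q_1\times Q_3)$-invariant function on $\Omega$, and it is integrable on $\Omega/Q_3$ by (5.1). So $Q_1\prec_{x,z}Q_3$ wherever $f>0$. By Fubini's theorem, $f(x,z)>0$ for almost every triple with $(x,y)\in E$ and $(y,z)\in E'$. This proves the claim.

Since $Q_1\prec_{x,y}Q_2$ is equivalent to $Q_2\succ_{y,x}Q_1$, the relation $\sim$ is symmetric and transitive in the same sense. With Proposition 3.3 and Lemma 3.1, this shows that for almost every $(x,x',y)$,
$$\sigma_{x,y}(P)=\sigma_{x',y}(P)\iff P\sim_{x,x'}P .$$
Fix a generic $y$ and let $\mathcal P_P$ be the partition into level sets of $x\mapsto\sigma_{x,y}(P)$. Then
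$$\bigcup_{F\in\mathcal P_P}F\times F=\{(x,x'):\sigma_{x,x'}(P)=P\}.$$
The right side is $H$-invariant, so $H$ permutes the pieces. Formula (3.1) gives (a).

Since $P\times H$ is ergodic on $\Sigma$, the group $H$ is transitive on the pieces and $P\times H_F$ is ergodic on $F$. By (a), $m(F/N(P))\le m(\Sigma/G)$. This proves (b).

For (c), intersect $F\times F$ with a witness for $P\prec P$ and a witness for $P\succ P$, and use (5.1). ∎

**Proposition 5.2.** *Let $F\in\mathcal P_P$, and let $\mathcal R$ be an $H_F$-invariant partition of $S=F/P$. There exist:*

* *a locally compact second countable (lcsc) group $L$ and a homomorphism $\pi:H_F\to L$;*
* *a continuous, proper, transitive action of $L$ on a locally compact space $Z$, preserving a Radon measure $\nu$;*
* *a free proper action of $P^\perp$ on $Z$ that commutes with $L$ and has $\nu(Z/P^\perp)<\infty$;*
* *an $(H_F\times P^\perp)$-equivariant map $\Phi:S\to Z$ with $\Phi_*m=\nu$.*

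*Moreover, $\mathcal R$ is the pullback of an $L$-invariant partition of $Z$ into open sets.*

*Proof.* **The space.** Take a non-null set $E\subseteq S\times S$ as in Proposition 5.1(c). Define
$$\phi:S\to Z_0=L^2(S)\times\mathcal R,\qquad\phi(x)=(1_{E_x},\ \text{the piece containing }x).$$
This map is $H_F$-equivariant. Give $Z_0$ the sum of the truncated norm metric and the discrete metric. Give $Z_0^{P^\perp}$ a sum $d$ of the coordinate metrics, with positive summable weights. This is a complete separable metric space. The group $H_F$ acts on it by isometries, which commute with the shift action of $P^\perp$.

Put $\Phi(x)=(\phi(g^{-1}x))_{g\in P^\perp}$ and $\nu=\Phi_*m$, and let $Z$ be the support of $\nu$. By ergodicity, every metric neighborhood of an $H_F$-orbit in $Z$ is conull. So every orbit is dense.

If $S_0\subseteq S$ has finite measure, then $x\mapsto\langle1_{E_x},1_{S_0}\rangle$ is integrable, and it is nonzero for a suitable $S_0$. So some nonempty open subset of $Z$ has finite measure. Fix $z\in Z$ and $\varepsilon>0$ with $\nu(B(z,2\varepsilon))<\infty$.

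**Local compactness.** Let $H_\varepsilon=\{h\in H_F:d(hz,z)<\varepsilon\}$. We claim that $H_\varepsilon z'$ is totally bounded for every $z'\in Z$. Given $\delta>0$, choose $E'$ as in Proposition 5.1(c) such that
$$E''=E'\cap\big(\Phi^{-1}B(z,\varepsilon)\times\Phi^{-1}B(z',\delta)\big)$$
is not null. Suppose $h_1,\dots,h_n\in H_\varepsilon$ and the points $h_iz'$ are $2\delta$-separated. Then the sets $h_iE''$ are disjoint. They lie in $E'\cap(\Phi^{-1}B(z,2\varepsilon)\times S)$, which has finite measure. This bounds $n$ and proves the claim.

Let $L$ be the closure of the image of $H_F$ in the Polish group $\mathrm{Isom}(Z)$. The set $H_\varepsilon$ is symmetric, so its image is relatively compact by the Arzelà–Ascoli theorem. Hence the open set $L_\varepsilon=\{\ell\in L:d(\ell z,z)<\varepsilon\}$ is relatively compact, and $L$ is lcsc.

If $\ell_nz$ converges, then $\ell_N^{-1}\ell_n\in L_\varepsilon$ for all large $N$ and $n$, so $(\ell_n)$ has a convergent subsequence. Thus the orbit map $L\to Z$ is proper. Its image is dense and closed, so it is onto, and $Z\cong L/L_z$ with $L_z$ compact. The measure $\nu$ is locally finite and invariant under a dense subgroup, so it is $L$-invariant.

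The $\mathcal R$-coordinate at $1\in P^\perp$ defines a partition of $Z$ into open sets. It is invariant under $H_F$, hence under $L$, and it pulls back to $\mathcal R$.

**The action of $P^\perp$.** This action commutes with $L$ by density. Let $V\subseteq L$ be a compact symmetric identity neighborhood. If $gVz\cap Vz\ne\emptyset$, then $gVz\subseteq V^3z$. By (F), applied in $S$, this happens for only finitely many $g\in P^\perp$. So the action is proper, and it is free because $P^\perp$ is torsion-free. Pulling back a fundamental domain gives $\nu(Z/P^\perp)=m(S/P^\perp)<\infty$. ∎

## 6. Envelopes

An *envelope* of a RAAG $D$ consists of an lcsc group $L$, a closed subgroup $\widetilde D$ of finite covolume, and a continuous surjection $\widetilde D\to D$ with compact kernel $K$.

In Proposition 5.2, each point $z\in Z$ makes $L$ an envelope of $P^\perp$. Take the subgroup of those $\ell$ with $\ell gz=z$ for some $g\in P^\perp$, and the map $\ell\mapsto g$. The kernel is $K=L_z$, and the coset space is $Z/P^\perp$.

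In any envelope, $\widetilde D$ is unimodular, and hence so is $L$. Every compact subgroup of $\widetilde D$ lies in $K$. For an open subgroup $M\le L$, let $D_M$ denote the image of $\widetilde D\cap M$ in $D$. The group $\widetilde D\cap M$ has finite covolume in $M$, and it is cocompact in $M$ if $\widetilde D$ is cocompact in $L$.

Write $L^0$ for the identity component, and call a subgroup $O$ *basic* if it is open and $O/L^0$ is compact. By van Dantzig's theorem, every open subgroup contains a basic subgroup, and every compact subgroup lies in one. Any two basic subgroups are commensurable. By the Gleason–Yamabe theorem, a basic subgroup $O$ has a compact normal subgroup $N$ such that $O/N$ is a Lie group with finitely many components.

**Lemma 6.1.** *Let $L$ be an envelope of $D$.*

(a) *If $O$ is basic, then $D_O$ is commensurated in $D$. If $D_O=1$, then $O$ is compact.*

(b) *If the graph of $D$ is not a join and $D_M$ lies in a proper parabolic subgroup for some open $M$, then $L^0$ is compact.*

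(c) *If $L^0$ is compact, then $\widetilde D$ is cocompact.*

*Proof.* (a) The subgroup $O$ is commensurated in $L$, which gives the first assertion. If $D_O=1$, then $O$ has a compact subgroup of finite covolume, so $O$ is compact.

(b) Apply (a) and Lemma 2.1(a) to a basic subgroup of $M$.

(c) Let $U$ be a compact open subgroup. The $U$-orbit of $\ell\widetilde D$ in $L/\widetilde D$ has measure
$$\mathrm{Haar}_L(U)\big/\mathrm{Haar}_{\widetilde D}(\widetilde D\cap\ell^{-1}U\ell)\ \ge\ \mathrm{Haar}_L(U)\big/\mathrm{Haar}_{\widetilde D}(K).$$
So there are finitely many orbits. ∎

The next lemma handles case (II) of Lemma 2.2. It uses three published results.

* [PW, Section 3]. A self-quasi-isometry of a finite free product of finitely generated groups, each cyclic or one-ended, sends each one-ended factor to within finite Hausdorff distance of a coset of a factor.
* [BFS, Theorem F]. A finitely generated torsion-free group with positive first $\ell^2$-Betti number that is a non-cocompact lattice in an lcsc group is virtually free. (The ambient group is automatically compactly generated; see [BFS, Section 1.2].)
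* [Ho, Theorem XV.3.1]. In a Lie group with finitely many components, every compact subgroup lies in a maximal compact subgroup $K_1$. There are $\mathrm{Ad}(K_1)$-invariant subspaces $V_1,\dots,V_r$ of the Lie algebra such that $(v_1,\dots,v_r,k)\mapsto e^{v_1}\cdots e^{v_r}k$ is a diffeomorphism from $\prod V_i\times K_1$ onto the group.

**Lemma 6.2.** *Suppose the graph of $D$ is disconnected and has a component $I$ that is a clique with at least two vertices. In every envelope of $D$, the group $L^0$ is compact, and there is an open subgroup $M\ge K$ with $D_M=\langle I\rangle$.*

*Proof.* **First suppose that $\widetilde D$ is cocompact.** Then $L$ is compactly generated and quasi-isometric to $D$. Let $\widetilde I\le\widetilde D$ be the preimage of the one-ended free factor $\langle I\rangle$. Let $M$ be the subgroup of all $\ell$ for which $\ell\widetilde I$ is at finite Hausdorff distance from $\widetilde I$.

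By [PW], $M$ has countable index. It is a countable union of closed sets, so it is open by Baire's theorem. It contains $K$. Distinct cosets of an infinite free factor are at infinite Hausdorff distance, so $D_M=\langle I\rangle$. By Lemma 6.1(b), $L^0$ is compact.

**In general,** by Lemma 6.1(c) and the first case, it suffices to prove that $L^0$ is compact. The connected group $L^0$ has a largest compact normal subgroup, which is normal in $L$. The quotient of $L$ by it is again an envelope of $D$. So we may assume that this subgroup is trivial.

The group $D$ is a lattice in $N_L(K)/K$. It has positive first $\ell^2$-Betti number, being a free product of two infinite groups, and it contains $\mathbb Z^2$. By [BFS], this lattice is cocompact. The first case, applied to the envelope $N_L(K)$, shows that $N_L(K)^0$ is compact.

Take a basic subgroup $O\ge K$ and a Lie quotient $\overline O=O/N$ as above. Then $L^0\cap N=1$, so $L^0\to\overline O{}^0$ is an isomorphism. Apply [Ho] with $K_1$ containing the image $\overline K$ of $K$. If $e^{v_1}\cdots e^{v_r}k$ normalizes $\overline K$, uniqueness of the decomposition shows that $\mathrm{Ad}(\overline K)$ fixes each $v_i$. Hence $N_{\overline O}(\overline K)\subseteq YK_1$, where $Y$ is a connected set that contains $1$ and centralizes $\overline K$.

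The lift of $Y$ to $L^0$ centralizes $K$, since the relevant commutators lie in $L^0\cap N$. So this lift lies in the compact group $N_L(K)^0$. It follows that $N_{\overline O}(\overline K)$ is compact, and hence so is $\widetilde D\cap O$. Thus $D_O=1$, and $O$ is compact by Lemma 6.1(a). ∎

The last lemma of this section is a variant of known facts on elements with relatively compact conjugacy classes; compare [Mö]. An element is *periodic* if it lies in a compact subgroup. We use Willis's theorem [Wi] that the periodic elements of a totally disconnected locally compact group form a closed set. The same then holds in any locally compact group with compact identity component.

**Lemma 6.3.** *Let $L$ be an envelope of $D$ with $L^0$ compact. Let $M\ge K$ be open, and let $s$ be in the center of $D_M$. Then any lift $\tilde s\in\widetilde D$ of $s$ normalizes a compact open subgroup $U\ge K$.*

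*Proof.* The compact set $K\cup K\tilde s\cup K\tilde s^{-1}$ is normalized by the cocompact subgroup $\widetilde D\cap M$ of $M$. So the union $Q$ of its $M$-conjugates is compact. Let $\mathcal C$ be the set of periodic elements of $Q^2$. It is compact, symmetric and normalized by $M$, and it contains $K$. Every periodic element lies in a compact open subgroup, so $\mathcal C$ is covered by finitely many compact subgroups $U_1,\dots,U_k$.

We use Dietzmann's rearrangement argument. Write an element of $\langle\mathcal C\rangle$ as $c_1\cdots c_n$ with $c_j\in\mathcal C\cap U_{i_j}$, choosing $(i_1,\dots,i_n)$ lexicographically least for this $n$. The identity $c_jc_{j+1}=c_{j+1}(c_{j+1}^{-1}c_jc_{j+1})$ shows that the indices are nondecreasing. Hence $\langle\mathcal C\rangle\subseteq U_1\cdots U_k$, and its closure $W$ is a compact normal subgroup of $M$.

Take a compact open subgroup $V\le M$ and put $V'=V\cap\tilde sV\tilde s^{-1}\cap\tilde s^{-1}V\tilde s$. For $v\in V'$ we have $\tilde s^{\pm1}v\tilde s^{\mp1}v^{-1}\in Q^2\cap V\subseteq W$. So $\tilde s$ normalizes $U=WV'$. ∎

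## 7. Superrigidity

**Theorem 7.1.** *Let $\Gamma$ satisfy (1) of Theorem A. Let $\Sigma$ be a coupling of $G=G_\Gamma$ with a countable group $H$, such that every vertex acts ergodically on $X=\Sigma/H$. Then $\Sigma$ has a $(G\times H)$-invariant partition into sets of finite measure.*

*Proof.* Take $s,A,B,C,D$ from Lemma 2.2, satisfying (I) or (II). The groups $A$ and $B$ are admissible and ergodic on $X$, so Section 5 applies to both. For a vertex $u$, a *$u$-partition* is a $(\langle u\rangle\times H)$-invariant partition of $\Sigma$ into sets of finite measure.

**Step 1.** *There is an $(\langle s\rangle\times H)$-invariant partition $\mathcal Q_0$ refining $\mathcal P_A$, whose pieces $\Sigma'$ are $B$-invariant and satisfy $m(\Sigma'/B)<\infty$.*

Fix $F_B\in\mathcal P_B$. The pieces of $\mathcal P_A$ are $B$-invariant, so they induce a partition $\mathcal R$ of $F_B/B$. Apply Proposition 5.2 to $B$ and $\mathcal R$, and fix $z\in Z$. This gives an envelope $L$ of $D=B^\perp$.

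In case (I), let $Z'$ be the open piece containing $z$ and let $M\le L$ be its stabilizer. This is an open subgroup containing $K$. The set $Z'$ is clopen and $\nu$ has full support. So Proposition 5.1(a) shows that an element $g\in D$ preserves $Z'$ if $g\in N(A)$, and moves it off itself otherwise. Hence $D_M=D\cap N(A)$. This parabolic subgroup has $s$ in its center, so it is proper in $D$. By Lemma 6.1(b), $L^0$ is compact.

In case (II), Lemma 6.2 shows that $L^0$ is compact, and it gives an open subgroup $M\ge K$ such that $D_M$ is abelian and contains $s$.

In both cases, Lemma 6.3 gives a compact open subgroup $U\ge K$ normalized by $\tilde s$. The compact open sets $\ell Uz$ form an $L$-invariant partition of $Z$. It is also $s$-invariant, because
$$s(\ell Uz)=\ell U\tilde s^{-1}z=\ell\tilde s^{-1}Uz .$$
Pull this partition back to $F_B$, translate it by $H$ to the other pieces of $\mathcal P_B$, and take the common refinement with $\mathcal P_A$.

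**Step 2.** *There is an $s$-partition.*

Fix $\Sigma'\in\mathcal Q_0$, and let $F_A\in\mathcal P_A$ contain it. Let $\Theta$ be the stabilizer of $\Sigma'$ in $\langle s\rangle\times H$. Since $s$ is ergodic on $X$, the group $\langle s\rangle\times H$ is transitive on $\mathcal Q_0$, and $\Theta$ is ergodic on $\Sigma'$. It therefore suffices to find a $\Theta$-invariant partition of $\Sigma'$ into sets of finite measure.

Apply Proposition 5.2 to $A$ and $F_A$, with the trivial partition. From now on $L,\pi,Z,\nu$ denote these new data. Let $\Psi$ be the composite $\Sigma'\to F_A/A\to Z$. It is $B$-equivariant. Since $s\in A$, it is also equivariant for the homomorphism
$$\theta:\Theta\to L,\qquad\theta(s^n,h)=\pi(h).$$
Put $J=\overline{\theta(\Theta)}$ and $\nu'=\Psi_*(m|_{\Sigma'})$.

The measure $\nu'$ is absolutely continuous with respect to $\nu$. It is $\sigma$-finite, since it gives mass $m(\Sigma'/B)<\infty$ to a fundamental domain for $B$ in $Z$. Its density is finite and $\theta(\Theta)$-invariant, so by ergodicity it takes only one nonzero value. Thus $\nu'\le\kappa\nu$ for some constant $\kappa$.

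As $J$ acts properly, its orbit space is countably separated. The ergodic measure $\nu'$ is therefore carried by one orbit $Jz$, and so $\nu(Jz)>0$. Use this point $z$ to regard $L$ as an envelope of $C=A^\perp$, with $K=L_z$.

We claim that $J^0$ is abelian. Choose a compact set $Z_1\subseteq Z$ with $\nu'(Z_1)>0$, and let $V\subseteq L$ be compact. If $h\in\Theta\cap H$ and $\theta(h)\in V$, then $h\Psi^{-1}(Z_1)\subseteq\Psi^{-1}(VZ_1)$, a set of finite measure. By (F), there are only finitely many such $h$. So $\Lambda=\theta(\Theta\cap H)$ is a discrete normal subgroup of $J$. The quotient $J/\Lambda$ has a dense cyclic subgroup, so it is abelian. Hence the connected group $[J^0,J^0]$ lies in $\Lambda$ and is trivial.

Take a basic subgroup $O\ge K$ and a Lie quotient $\overline O=O/N$ with $N$ compact. Let $\overline J$ and $\overline K$ be the images of $J\cap O$ and $K$. The group $\overline J{}^0$ is the image of $J^0$, so it is abelian.

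Since $\nu(Jz)>0$ and the indices $[J:J\cap O]$ and $[\overline J:\overline J{}^0]$ are countable, the $\overline J{}^0$-orbit of the base point has positive measure in the manifold $\overline O/\overline K$. This orbit is therefore open. It is also closed, so it is a connected component. Hence $\overline J{}^0$ is cocompact in $\overline O$. Both groups are unimodular, so the abelian group $\overline J{}^0$ has finite covolume. It follows that $\overline O$, and hence $O$, is amenable.

Thus $C_O$ is an amenable commensurated subgroup of the centerless RAAG $C$. By Lemmas 2.1(b) and 6.1(a), $O$ is compact. The non-null sets $\Psi^{-1}(\ell Oz)$ form the required partition of $\Sigma'$.

**Step 3.** *Propagation along $\Gamma$.* This adapts [HHI, Lemma 4.2] to an arbitrary target group.

First, a finite partition $\xi$ of $X$ that is invariant under one vertex $u$ is invariant under $G$. Indeed, suppose $\xi$ has $p$ pieces. Since $u$ is ergodic, it permutes them cyclically, and they are the ergodic components of $u^p$. So every neighbor of $u$ permutes them. Now use that $\Gamma$ is connected.

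Let $\mathcal Q$ be a $u$-partition. The group $\langle u\rangle\times H$ is transitive on its pieces. By (F), their stabilizers in $H$ are finite, of a common order $k(\mathcal Q)$. The sets $HF$, for $F\in\mathcal Q$, form a partition $\xi(\mathcal Q)$. It comes from a $u$-invariant partition of $X$ into sets of equal measure, so it is finite and $G$-invariant.

If a $u$-partition $\mathcal Q'$ refines $\mathcal Q$, then $k(\mathcal Q')\le k(\mathcal Q)$. In case of equality,
$$\mathcal Q'=\mathcal Q\vee\xi(\mathcal Q').\tag{7.1}$$
To see this, suppose that pieces $F'$ and $hF'$ of $\mathcal Q'$ lie in the same piece $F$ of $\mathcal Q$. Then $h$ stabilizes $F$, and hence $F'$.

Among all vertices $u$ and all $u$-partitions, choose $\mathcal Q$ with $k(\mathcal Q)$ minimal. This is possible by Step 2. If $\mathcal Q$ is not $G$-invariant, there are adjacent vertices $v,v'$ such that $v$ preserves $\mathcal Q$ and $v'$ does not. Then $v'\mathcal Q$ and $\mathcal Q'=\mathcal Q\vee v'\mathcal Q$ are $v$-partitions with the same minimal value of $k$. By (7.1), with $\xi=\xi(\mathcal Q')$,
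$$\mathcal Q'=\mathcal Q\vee\xi=v'\mathcal Q\vee\xi .$$
So $\mathcal Q'$ is preserved by $v'$ and by every vertex that preserves $\mathcal Q$. After finitely many repetitions we obtain a $G$-invariant partition. ∎

**Proof of (1)⇒(2) and of the last assertion of Theorem A.** By (W), there is a coupling $\Sigma$ with $X=\Sigma/H$ and $Y=\Sigma/G$. Let $F$ be a piece of the partition given by Theorem 7.1, and let $\Delta\le G\times H$ be its stabilizer. By (F), $\Delta\cap G=1$ and $N=\Delta\cap H$ is finite. So the projections $G_0\le G$ and $H_0\le H$ of $\Delta$ satisfy $H_0\cong\Delta$ and $G_0\cong\Delta/N$.

The group $G\times H$ is transitive on the pieces. Hence $X$ is induced from $G_0\curvearrowright F/N$, and $Y$ is induced from $H_0\curvearrowright F$, where both groups act through $\Delta$. Both indices are finite because $m(F)>0$.

The subgroup $N$ is normal in $H_0$, so it has finitely many conjugates in $H$. By Dietzmann's lemma, its normal closure $N'$ is finite. As $H_0/N$ is torsion-free, $N'\cap H_0=N$. Thus $H/N'\curvearrowright Y/N'$ is induced from $H_0/N\curvearrowright F/N$, and the actions are virtually conjugate.

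If all finite-index subgroups of $G$ are ergodic on $X$, then $G_0=G$, and
$$m(\Sigma/G)/m(\Sigma/H)=|N|\,[H:H_0].$$
When the crossed products are isomorphic, (W) lets us choose $\Sigma$ so that this ratio is $1$. Then $N=1$ and $H_0=H$, so the actions are conjugate. ∎

## 8. Sharpness

The implications (2)⇒(3)⇒(4) in Theorem A are immediate. To prove (4)⇒(1), assume that (1) fails. We construct an irreducible action of $G=G_\Gamma$ that is SOE to an action of a group $H$ not virtually isomorphic to $G$.

It is enough to find a coupling $\Sigma_0$ of $G$ with such an $H$, and an automorphism $\varphi$ of $G$, such that $\varphi(v)$ is ergodic on $\Sigma_0/H$ for every vertex $v$. Indeed, put $\Sigma=\Sigma_0\times[0,1]^G$, where $G$ acts on the second factor by the Bernoulli shift and $H$ acts trivially on it. Then $G\curvearrowright\Sigma/H$ is free and irreducible, and $H\curvearrowright\Sigma/G$ is free and ergodic.

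Let $\Lambda_0=\bigoplus_{\mathbb N}\mathbb Z/2$. By Dye's theorem [Dy], every free ergodic pmp action of $\mathbb Z$ has the same orbits as a free action of $\Lambda_0$.

### Case 1: there is a cone vertex

Write $G=\langle z\rangle\times G'$, where $z$ is a cone vertex. Take an ergodic coupling $\Sigma_1$ of $\langle z\rangle$ with $\Lambda_0$. Then $\Sigma_0=\Sigma_1\times G'$ couples $G$ with $H=\Lambda_0\times G'$, which is not finitely generated. Let $\varphi$ fix $z$ and send every other vertex $v$ to $vz$. Every $\varphi(v)$ acts on $\Sigma_0/H$ as $z$ does, hence ergodically.

### Case 2: the graph is disconnected

Write $G=G_1*G_2$ accordingly, and let $G_0$ be the kernel of the map $G\to\mathbb Z/2$ sending each vertex to $1$. The action on $\mathbb Z/2\times[0,1]^G$ is irreducible and is induced from $G_0\curvearrowright[0,1]^G$.

The quotient by $G_0$ of the Bass–Serre tree of $G_1*G_2$ has two vertices and two edges. So $G_0=G'*\mathbb Z$ for some $G'$. Replace the action of this factor $\mathbb Z$ by a free action of $\Lambda_0$ with the same orbits. This gives an action of $H=G'*\Lambda_0$ with the same orbits as $G_0$. It is free, because a nontrivial reduced word of $H$ moves almost every point as some nontrivial reduced word of $G_0$ does. Again $H$ is not finitely generated.

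### Case 3: the remaining graphs

Now $\Gamma$ has an edge, and the link of each vertex is contained in the link of another. We combine irreducible lattices, as in [MS, Example 2.22], with the construction of Januszkiewicz and Świątkowski [JS].

**The graph.** Let $\mathsf L_1,\dots,\mathsf L_k$ be the distinct maximal links. Each $\mathsf L_i$ is the link of two distinct vertices $a_i,b_i$, which are necessarily nonadjacent. For each vertex $v$, choose $i(v)$ with $\mathrm{lk}(v)\subseteq\mathsf L_{i(v)}$.

If $v$ and $w$ are adjacent, then both $v$ and $a_{i(v)}$ are adjacent to both $w$ and $a_{i(w)}$. So there is an automorphism $\varphi$ that fixes all the $a_i,b_i$ and sends each other vertex $v$ to $va_{i(v)}$. Since $\Gamma$ has an edge, we may also assume that $a_1$ and $a_2$ are adjacent. Then $a_1,a_2,b_1,b_2$ span the square mentioned in the introduction.

Let $\Gamma'$ be obtained from $\Gamma$ by identifying $a_i$ with $b_i$ for each $i$. Then $G$ is the graph product over $\Gamma'$ of $k$ copies of $\mathbb F_2$ and some number $r\ge0$ of copies of $\mathbb Z$.

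**The local groups.** Let $\mathbb S=\mathrm{SL}_2(\mathbb Q_2)$ and $\mathbb K=\mathrm{SL}_2(\mathbb Z_2)$. The group $\mathbb S$ acts on the trivalent tree, preserving the bipartition and transitively on edges. The set $\mathbb S/\mathbb K$ is one of the two classes of vertices.

Take an edge $xy$. Let $y_1,y_2$ be the other neighbors of $x$, and $x_1,x_2$ the other neighbors of $y$. Choose $g_j\in\mathbb S$ with $g_jx_j=x$ and $g_jy=y_j$. By ping-pong, $g_1$ and $g_2$ generate a copy of $\mathbb F_2$ acting freely on the vertices, with fundamental domain $\{x,y\}$. So this $\mathbb F_2$ is simply transitive on $\mathbb S/\mathbb K$.

Put $L=\mathbb S^k\times\mathbb Z^r$, with subgroups $K=\mathbb K^k$ and $\overline G=\mathbb F_2^k\times\mathbb Z^r$. Then $L=\overline GK$ and $\overline G\cap K=1$.

**An ambient group for $G$.** For a vertex $j$ of $\Gamma'$, let $E_j$ be $\mathbb S/\mathbb K$ or $\mathbb Z$, according to its vertex group. The group $L$ acts, with open vertex stabilizers, on the connected cube complex
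$$\mathcal Z=\bigcup_{\text{cliques }I\subseteq\Gamma'}\ \prod_{j\in I}\mathrm{Cone}(E_j)\times\prod_{j\notin I}E_j .$$
Let $\widehat L\le L\times\mathrm{Aut}(\widetilde{\mathcal Z})$ consist of the pairs formed by an element of $L$ and a lift of it to the universal cover. Here $\mathrm{Aut}(\widetilde{\mathcal Z})$ has the topology of pointwise convergence on vertices.

Each vertex group is simply transitive on its $E_j$. So the preimage of $\overline G$ in $\widehat L$ is the graph product $G$, with its natural map to $\overline G$; see [JS] and [Da, Section 2.3].

The group $K$ is the stabilizer of a vertex of $\prod_jE_j$. It lifts continuously onto the stabilizer $\widehat K$ of a lift of that vertex. So $\widehat K$ is compact and open, $\widehat L=G\widehat K$, and $G\cap\widehat K=1$. Hence $\widehat L$ is lcsc and $G$ is a cocompact lattice in it.

**The second lattice.** Choose a totally real number field of even degree at least $k$ in which $2$ splits completely. For example, adjoin to $\mathbb Q$ the square roots of enough primes congruent to $1$ modulo $8$. Take the quaternion algebra ramified exactly at the real places, and a set $S$ of $k$ places above $2$.

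An $S$-arithmetic subgroup $\Lambda$ of its norm-one group is a cocompact lattice in $\mathbb S^k$ [Ma]. By strong approximation, each factor $\mathbb S$ is ergodic on $\mathbb S^k/\Lambda$. By the Howe–Moore theorem, each factor is mixing.

Let $H\le\widehat L$ be the preimage of $\Lambda\times\mathbb Z^r$. It is a cocompact lattice, so $\Sigma_0=\widehat L$ is a coupling of $G$ and $H$, with $\Sigma_0/H=\mathbb S^k/\Lambda$. Each $\varphi(v)$ acts on this space as a nontrivial element of the discrete subgroup $\mathbb F_2$ of one factor. So it acts ergodically.

It remains to see that $H$ is not virtually isomorphic to $G$. Since $a_1$ and $a_2$ are adjacent, $\mathbb S^2\times\mathbb K^{k-2}$ fixes a vertex of $\mathcal Z$ and therefore lifts to $\widehat L$. So $H$ contains a copy of $\Lambda\cap(\mathbb S^2\times\mathbb K^{k-2})$, which is an irreducible cocompact arithmetic lattice in $\mathbb S^2$.

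This group is infinite and finitely generated. By Margulis's normal subgroup theorem [Ma], all its finite-index subgroups have finite abelianization. On the other hand, RAAGs are residually torsion-free nilpotent [DK], so every nontrivial finitely generated subgroup of $G$ maps onto $\mathbb Z$. Hence $H$ is not virtually isomorphic to $G$. This completes the proof of Theorem A. ∎

The actions in Case 3 need not be mixing. Theorem A therefore does not decide which of the groups in that case have all their mixing actions superrigid.
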